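# Beating 1/2 for Submodular Maximization over Two Matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(1/2+10^{-6})$-approximation for maximizing a monotone submodular function over the common independent sets of two matroids. The same guarantee holds for matchings in general graphs. The best previous ratio, even for bipartite matchings, was $1/2-\varepsilon$ and dates from 2009. As a corollary we obtain the first ratio above $1/2$ for weighted 3-matroid intersection. The algorithm is a non-oblivious local search in the sense of Filmus and Ward, with a potential that depends on the ages of the elements and changes over time.

## 1. Introduction

Let $E$ be a set of $n$ elements, let $f:2^E\to\mathbb R_{\ge0}$ be monotone and submodular, and let $\mathcal I\subseteq 2^E$ be a nonempty down-closed family. Both $f$ and $\mathcal I$ are given by oracles. We want to maximize $f$ over $\mathcal I$. All approximation ratios below are at most 1.

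### Previous results

For one matroid the optimal ratio is $1-1/e$. It is attained by continuous greedy [CCPV] and by the non-oblivious local search of Filmus and Ward [FW], and it cannot be improved [NW, Fei].

For the intersection of two matroids, greedy gives $1/3$ [FNW]. In 2009, Lee, Mirrokni, Nagarajan and Sviridenko [LMNS] obtained $1/2-\varepsilon$ for two partition matroids, and Lee, Sviridenko and Vondrák [LSV] obtained $1/2-\varepsilon$ for two arbitrary matroids. Feldman, Naor, Schwartz and Ward [FNSW] proved the same ratio for 2-exchange systems, which include matchings and $b$-matchings in general graphs.

To our knowledge this ratio has not been improved, even for bipartite matchings. Chekuri et al. [CRSVZ] recently extended it to near-perfect bipartite matchings and near-maximum common independent sets. Better ratios are known for special objectives, such as vertex cover functions [HS]. The recent advances for $k$ matroids by Feldman and Ward [FeW] and by Singer and Thiery [ST] concern large $k$, and [ST] leaves small $k$ open.

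The two-matroid problem contains weighted 3-matroid intersection. The best known ratio there is $1/2$ [LSV, LOSZ], as recorded among the open questions of [ST]. Better ratios are known for weighted 3-set packing (see, e.g., [TW]). The asymptotically optimal algorithm of [HM] for weighted $k$-matroid intersection requires large $k$.

### New results

We show that $1/2$ is not the approximability threshold of these problems.

**Theorem 1.** There is a deterministic polynomial-time $(1/2+10^{-6})$-approximation algorithm for maximizing a nonnegative monotone submodular function over $\mathcal I$, whenever $\mathcal I$ is the intersection of two arbitrary matroids or a 2-exchange system.

**Corollary 2.** Weighted 3-matroid intersection has a deterministic polynomial-time $(1/2+10^{-6})$-approximation algorithm.

The improvement is numerically small and the degree of the polynomial is very large. We do not determine the optimal ratio for the submodular problem, which lies between our bound and $1-1/e$.

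### The idea

Filmus and Ward guide local search by a nonnegative combination of the values of subsets of the current solution. This rewards redundancy, that is, value that survives deletions. They treat one matroid and mention several matroids only as a possible application.

To see the obstacle for two matroids, think of a coverage function. The analysis of [LSV] averages over swaps along long alternating paths. Up to $\varepsilon$, the total gain is at least $\mathrm{OPT}-f(S)$ and the total loss is at most $f(S)$, which gives $1/2$. Redundancy does not obviously help, because one path may delete every element that covers a given point. We can cut the paths into shorter pieces, but an element at which we cut is then deleted twice as often.

We cut only at *old* elements, and we cut at all of them. Each piece then deletes at most two old elements, so a point covered by three old elements is never lost. The algorithm first builds such triple redundancy. It then keeps swapping for a time $t$, inserting only young elements. During this time the benefit of cutting decays like $e^{-t}$. The cost of cutting is the marginal value of the old elements given the young ones, and it decays like $e^{-2t}$. After a constant time the benefit exceeds the cost. Lemma 5 is the inequality that makes this work for every monotone submodular function.

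We borrow three further tools. Exchanges along irreducible paths come from [LSV] (see also [CVZ]). Coloring the solution to obtain an exactly computable Filmus–Ward potential is due to Buchbinder and Feldman [BF]. Time-dependent objectives appear in [Fel] and, for swaps in one matroid, in [GKSS].

### Conventions

Replacing $f$ by $f-f(\emptyset)$, we assume $f(\emptyset)=0$. Write $f(A\mid X)=f(A\cup X)-f(X)$. This is nonincreasing in $X$, even when the sets intersect. As a function of $A$ it is monotone and submodular, and it vanishes at $\emptyset$.

Fix $L=10^7$ and $\rho=L/(L+1)$, and let $O$ be an optimal solution. We may assume $f(O)>0$. Our algorithm is invariant under scaling $f$, so in the analysis we normalize
$$\rho f(O)=1 .$$

## 2. Swaps

A *swap* for $S\in\mathcal I$ is a pair $(A,B)$ such that
$$B\subseteq S,\quad A\subseteq E\setminus(S\setminus B),\quad |A|\le L,\quad |B|\le L+1,\quad (S\setminus B)\cup A\in\mathcal I .$$
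The empty swap is allowed, and an element may be deleted and reinserted in the same swap. Given swaps $(A_j,B_j)$ with weights $\lambda_j\ge 0$, the *load* of $e\in S$ is $\sum_{j:e\in B_j}\lambda_j$.

Following [FNSW], $\mathcal I$ is a *2-exchange system* if for all $S,S'\in\mathcal I$ there are sets $\Gamma_o\subseteq S\setminus S'$, for $o\in S'\setminus S$, with these properties:

- each $\Gamma_o$ has at most two elements;
- each element lies in $\Gamma_o$ for at most two $o$;
- $(S\setminus\bigcup_{o\in A}\Gamma_o)\cup A\in\mathcal I$ for every $A\subseteq S'\setminus S$.

For an independent set $I$ of a matroid, the *exchange graph* joins $e\in I$ to $o\notin I$ when $I-e+o$ is independent. We use two standard facts [Sch, Corollary 39.12a and Theorem 39.13]. Let $|J|=|I|$.

- **(M1)** If $J$ is independent, the exchange graph has a perfect matching between $I\setminus J$ and $J\setminus I$.
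- **(M2)** If it has exactly one such perfect matching, then $J$ is independent.

**Lemma 3.** Let $\mathcal I$ be as in Theorem 1, let $S\in\mathcal I$, and let $C\subseteq S$. There is a finite family of swaps $(A_j,B_j)$ for $S$, with $A_j\subseteq O$ and weights $\lambda_j\ge0$ of total at most $n$, such that:

- **(a)** $\sum_{j:o\in A_j}\lambda_j=\rho$ for every $o\in O$;
- **(b)** elements of $S\setminus C$ have load at most 1, and elements of $C$ have load at most 2;
- **(c)** $|B_j\cap C|\le2$ for every $j$.

*Proof.* We will add dummy elements to $S\setminus O$ and $O\setminus S$, obtaining disjoint sets $U$ and $V$ respectively, with $|U|=|V|\le|S\triangle O|$. We will also define a bipartite digraph on $U\cup V$ whose vertices can be covered by disjoint directed cycles. Cycles of length two are allowed.

A *strand* is a simple directed cycle, or a simple directed path with both ends in $U$, that has between 1 and $L$ vertices in $V$. It is *feasible* if deleting its $U$-vertices from $S$ and inserting its $V$-vertices, ignoring dummies, gives a set in $\mathcal I$. A feasible strand thus defines a swap. A strand is *good* if it and all strands that are subpaths of it are feasible.

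A nonnegative weighting of strands is *balanced* if each vertex of $V$ receives total weight exactly $\rho$ and each vertex of $U$ receives at most 1. A cycle cover gives a balanced weighting as follows. A cycle with at most $L$ vertices in $V$ gets weight $\rho$. In a longer cycle, every subpath with $L$ vertices in $V$ and $L+1$ vertices in $U$ gets weight $1/(L+1)$.

We first show that some balanced weighting uses only good strands.

*2-exchange systems.* Join each $o\in O\setminus S$ to the elements of $\Gamma_o$. The components of the resulting graph on $S\triangle O$ are paths and cycles. Close each path into an alternating cycle, adding one dummy if it has an odd number of vertices, and orient all the cycles. A strand that contains $o$ contains $\Gamma_o$. Hence every strand is feasible, and so every strand is good.

*Two matroids.* Add dummies to the smaller of $S$ and $O$ to get sets $\bar S,\bar O$ of equal size. Make the dummies coloops of both matroids. Put $U=\bar S\setminus\bar O$ and $V=\bar O\setminus\bar S$. For $e\in U$ and $o\in V$, include the arc $e\to o$ if $\bar S-e+o$ is independent in the first matroid, and the arc $o\to e$ if it is independent in the second. Applying (M1) to both matroids gives a cycle cover.

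For a strand $Q$ and $i\in\{1,2\}$, the arcs of $Q$ that come from matroid $i$ form a matching $F_i$ covering the $V$-vertices of $Q$. Call $Q$ *irreducible* if, for both $i$, the matching $F_i$ is the only perfect matching on its vertex set in the $i$-th exchange graph. By (M2) and down-closedness, an irreducible strand is feasible. A submatching of a unique perfect matching is unique on its own vertex set, so an irreducible strand is good.

The balanced weightings form a nonempty polytope. Choose one that minimizes $\sum_Q\lambda_Q|Q|^2$, where $|Q|$ is the number of vertices of $Q$. Suppose that some $Q$ with $\lambda_Q>0$ is not irreducible, and let $F_i'\ne F_i$ be another perfect matching on the vertices of $F_i$.

If $Q$ is a cycle, put $Q^\circ=Q$. If it is a path, close it into a cycle $Q^\circ$ by an auxiliary arc from its last vertex to its first. Take two copies of each arc of $Q^\circ$, and replace one copy of $F_i$ by $F_i'$. In the resulting multigraph every vertex has in-degree and out-degree 2.

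An arc $a\to b$ of $F_i'\setminus F_i$, together with the part of $Q^\circ$ from $b$ to $a$, forms a simple cycle that omits the successor of $a$ in $Q^\circ$. Extend this cycle to a decomposition of the multigraph into simple directed cycles, and then delete the auxiliary arcs. We obtain strands $Q_1,\dots,Q_r$ that cover each vertex of $Q$ exactly twice, and at least one of them has fewer vertices than $Q$.

Remove the weight of $Q$ and add $\lambda_Q/2$ to the weight of each $Q_k$. The weighting remains balanced, and
$$\tfrac12\sum_k|Q_k|^2<\tfrac12|Q|\sum_k|Q_k|=|Q|^2 .$$
This contradicts minimality. So every strand of positive weight is good.

*Cutting.* In either case, take a balanced weighting of good strands. If a strand has at least three vertices in $C$, cut it at all of them. A cut vertex belongs to both adjacent pieces, and the pieces inherit the weight of the strand. Each piece is a feasible strand that meets $C$ only at its ends. The total weight at a vertex of $C$ at most doubles, and it is unchanged at every other vertex.

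Take the swaps defined by the resulting strands. Add the swap $(\{e\},\{e\})$ with weight $\rho$ for each $e\in S\cap O$. Properties (a)–(c) follow. Every strand contains a vertex of $V$, so the total weight is at most $|V|+|S\cap O|\le n$. ∎

## 3. Gains and losses

The first estimate is the usual averaging argument, in conditional form.

**Lemma 4.** Take a family from Lemma 3. Let $X,Z\subseteq S$, and suppose that every element of $X$ has load at most $d$. Then
$$\sum_j\lambda_j f(A_j\mid X\cup Z)\ \ge\ 1-f(X\cup Z),\tag{1}$$
$$\sum_j\lambda_j\big[f(X\setminus B_j\mid Z\setminus B_j)-f(X\mid Z)\big]\ \ge\ -d\,f(X\mid Z),\tag{2}$$
$$\sum_j\lambda_j\big[f((X\setminus B_j)\cup A_j\mid Z\setminus B_j)-f(X\mid Z)\big]\ \ge\ 1-f(X\cup Z)-d\,f(X\mid Z).\tag{3}$$

*Proof.* Put $h=f(\cdot\mid Z)$. Order $O$ and $X$ arbitrarily, and write $O_{<o}$ and $X_{<e}$ for sets of predecessors.

By submodularity, $h(A_j\mid X)\ge\sum_{o\in A_j}h(o\mid X\cup O_{<o})$. By (a), the weighted sum over $j$ is at least
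$$\rho\,h(O\mid X)\ge\rho\,\big(f(O)-f(X\cup Z)\big)\ge1-f(X\cup Z).$$
This proves (1).

Again by submodularity, $h(X)-h(X\setminus B_j)\le\sum_{e\in X\cap B_j}h(e\mid X_{<e})$. The weighted sum over $j$ is at most $d\,h(X)$. Conditioning on $Z\setminus B_j$ instead of $Z$ can only increase a value, so (2) follows.

For (3), combine the same bounds with $h((X\setminus B_j)\cup A_j)\ge h(X\setminus B_j)+h(A_j\mid X)$. ∎

A *state* is a set $S\in\mathcal I$ partitioned into seven possibly empty color classes $X_1,\dots,X_5,W,Y$. Put
$$P=X_1\cup\dots\cup X_5,\qquad R=P\cup W.$$
We call the elements of $R$ *old* and those of $Y$ *young*. We measure the redundancy of the old elements by
$$T=\sum_{c=1}^5f(X_c)+f(W)-f(P)-f(R).$$
For a coverage function, a point contributes positively to $T$ only if at least three old classes cover it.

**Lemma 5 (cutting at old elements).** For any state, the family of Lemma 3 with $C=R$ satisfies
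$$\sum_j\lambda_j\big[f(S)-f(S\setminus B_j)\big]\ \le\ f(S)+f(R\mid Y)-\frac T4 .$$

*Proof.* Order $S$ so that $Y$ comes first. For $e\in S$ and $Z\subseteq S$, define
$$m_e=f(e\mid S_{<e}),\qquad a_e(Z)=m_e-f(e\mid S_{<e}\cup Z).$$
Each function $a_e$ is nonnegative and monotone. Telescoping gives
$$\sum_{e\in S}m_e=f(S),\qquad\sum_{e\in R}m_e=f(R\mid Y),\qquad\sum_{e\in S}a_e(Z)=f(S)-f(S\mid Z)=f(Z).\tag{4}$$
Write $X_6=W$ and
$$t_e=\sum_{c=1}^6a_e(X_c)-a_e(P)-a_e(R).$$
By (4), $\sum_{e\in S}t_e=T$.

Consider any $B\subseteq S$ with $|B\cap R|\le2$. Choose $1\le c<c'\le 6$ with $B\cap R\subseteq X_c\cup X_{c'}$. Then $X_c\subseteq P$ and $X_{c'}\subseteq R$, and the other four classes lie in $R\setminus B$. Monotonicity of $a_e$ gives
$$t_e\le4\,a_e(R\setminus B).$$
Consequently the number
$$q_e=\max\big\{f(e\mid S_{<e}\cup(R\setminus B)):\ B\subseteq S,\ |B\cap R|\le2\big\}$$
satisfies both $0\le q_e\le m_e$ and $q_e\le m_e-t_e/4$.

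Add the elements of $B_j$ to $S\setminus B_j$ in order. By submodularity and (c),
$$f(S)-f(S\setminus B_j)=\sum_{e\in B_j}f\big(e\mid S_{<e}\cup(S\setminus B_j)\big)\le\sum_{e\in B_j}q_e .$$
By (b), the weighted sum over $j$ is at most
$$\sum_{e\in S}q_e+\sum_{e\in R}q_e\ \le\ \sum_{e\in S}\Big(m_e-\frac{t_e}4\Big)+\sum_{e\in R}m_e\ =\ f(S)-\frac T4+f(R\mid Y).\qquad∎$$

## 4. The algorithm

To a state $\sigma$ we associate the vector $x(\sigma)=(s,p,w,v,y,z)$, where
$$s=f(S),\quad p=\sum_{c=1}^5f(X_c),\quad w=f(W),\quad v=f(W\mid P),\quad y=f(Y),\quad z=f(Y\mid R).$$
The potential at each step is a nonnegative linear combination of these six values.

A *move* applies a swap $(A,B)$ and gives all elements of $A$ one permitted color. The elements of $S\setminus B$ keep their colors.

Set $\delta=1.2\cdot10^{-6}$ and $\alpha=\frac12+\delta$. There are four phases. For each phase $k$, the table specifies a duration $\tau_k$, the permitted colors, and the six coordinates of an affine map $x\mapsto D_kx+b_k$.

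| | Phase 1 | Phase 2 | Phase 3 | Phase 4 |
|---|---|---|---|---|
| duration | $20$ | $\ln3$ | $\ln108$ | $\ln\frac{28}{27}$ |
| colors | $X_1,\dots,X_5$ | $W$ | $Y$ | $Y$ |
| $s$ | $1-2s$ | $1-2s$ | $1-2s$ | $1-\frac72s+y+\frac z2+\frac{p+w+v}4$ |
| $p$ | $1-\frac65p$ | $-p$ | $-p$ | $-2p$ |
| $w$ | $0$ | $1-2w$ | $-w$ | $-2w$ |
| $v$ | $0$ | $1-\alpha-v$ | $-v$ | $-2v$ |
| $y$ | $0$ | $0$ | $1-2y$ | $1-2y$ |
| $z$ | $0$ | $0$ | $1-\alpha-z$ | $1-\alpha-z$ |

Let $N=\max\{n,N_0\}$, where $N_0\ge4$ is the absolute constant of Lemma 7 below. Phase $k$ consists of $\ell_k$ steps, where $\ell_k$ is any integer with $|\ell_k-\tau_kN|\le1$. Number all the steps $1,\dots,\ell$, and let $k(i)$ be the phase of step $i$. Define
$$K_i=\mathrm{Id}+\tfrac1N D_{k(i)},\qquad \gamma_\ell=(1,0,0,0,0,0),\qquad \gamma_{i-1}=K_i^{\mathsf T}\gamma_i .$$
The off-diagonal entries of each $D_k$ are nonnegative and the diagonal entries are at least $-7/2$. Hence every $K_i$ and every $\gamma_i$ is entrywise nonnegative.

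> **Algorithm.** Start from the empty state $\sigma_0$. For $i=1,\dots,\ell$, consider all states reachable from $\sigma_{i-1}$ by one move permitted in phase $k(i)$. Let $\sigma_i$ be one that maximizes the potential $\gamma_i\cdot x(\sigma_i)$. Return the visited set $S$ with the largest value $f(S)$.

There are $O(N)$ steps. Each examines $n^{O(L)}$ moves and uses $O(1)$ oracle calls per move. The vectors $\gamma_i$ do not depend on $f$, and their entries are rationals with $O(N\log N)$ bits. The algorithm is therefore deterministic and runs in polynomial time.

## 5. Analysis

The table gives lower bounds on the expected change of $x$ under a suitable random move.

**Lemma 6.** If $f(S)\le\alpha$ in the state $\sigma=\sigma_{i-1}$, there is a distribution over the moves permitted at step $i$ whose outcome $\sigma'$ satisfies, coordinatewise,
$$\mathbb E\,x(\sigma')\ \ge\ K_i\,x(\sigma)+\tfrac1N b_{k(i)}.$$

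*Proof.* Apply Lemma 3 with $C=\emptyset$ in phases 1–3 and with $C=R$ in phase 4. Choose swap $j$ with probability $\lambda_j/N$, and choose the empty swap with the remaining probability. In phase 1, choose one of the five colors uniformly and independently.

Call $N$ times the expected change of a coordinate its *drift*. We must show that each drift is at least the corresponding table entry. The zero entries concern classes that are empty before and after the move, so they hold with equality.

*Phases 1–3.* All loads are at most 1.

- Applying (3) with $(X,Z)=(S,\emptyset)$ gives $1-2s$. In the same way, $(W,\emptyset)$ gives $1-2w$ in phase 2, and $(Y,\emptyset)$ gives $1-2y$ in phase 3.
- In phase 1, class $X_c$ receives the inserted elements with probability $1/5$. By (2) and (3), the drift of $f(X_c)$ is at least $\frac15(1-f(X_c))-f(X_c)$. Summing over $c$ gives $1-\frac65p$.
- In phase 2, (3) with $(X,Z)=(W,P)$ gives $1-f(S)-v\ge1-\alpha-v$. In phase 3, (3) with $(X,Z)=(Y,R)$ gives $1-f(S)-z\ge1-\alpha-z$.
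- The entries $-p$, $-w$ and $-v$ concern classes that receive no elements. They follow from (2).

*Phase 4.* Old elements have load at most 2, and no old elements are inserted. So (2) gives the entries $-2p$, $-2w$ and $-2v$. Young elements still have load at most 1, so the bounds for $y$ and $z$ are the same as in phase 3.

For $s$, we use
$$f((S\setminus B_j)\cup A_j)-f(S)\ \ge\ f(A_j\mid S)-\big[f(S)-f(S\setminus B_j)\big].$$
By (1) and Lemma 5, the drift of $s$ is at least $1-2s-f(R\mid Y)+T/4$. We have $f(R\mid Y)=s-y$, $f(R)=s-z$ and $f(P)=s-z-v$. Hence $T=p+w+v-2s+2z$, and substituting gives the table entry. ∎

Define a sequence of vectors, independent of $f$, by
$$\xi_0=0,\qquad \xi_i=K_i\,\xi_{i-1}+\tfrac1N b_{k(i)}.\tag{5}$$

**Lemma 7.** There is an absolute constant $N_0\ge4$ such that, for all $N\ge N_0$, the first coordinate of $\xi_\ell$ exceeds $\alpha$.

*Proof.* Recurrence (5) is Euler's method with step $1/N$ for the system that starts at $0$ and follows $\dot x=D_kx+b_k$ for time $\tau_k$, for $k=1,2,3,4$ in turn. This system is fixed, so $\xi_\ell$ is within $O(1/N)$ of its final value, with an absolute implied constant. It therefore suffices to show that the system ends with $s>\alpha$. In the rest of this proof, $s,p,w,v,y,z$ denote its solution and $H=p+w+v$.

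After phase 1 we have $s=\frac12(1-e^{-40})$ and $p=\frac56(1-e^{-24})$. The bound $s\ge\frac12-e^{-40}$ persists through phases 2 and 3.

After phase 2,
$$p=\tfrac5{18}(1-e^{-24}),\qquad w=\tfrac49,\qquad v=\tfrac23\big(\tfrac12-\delta\big).$$
Since $e^{-24}<10^{-10}$, this gives $H\ge\frac{19}{18}-\delta$.

Put $\theta=e^{-\tau_3}=1/108$. At time $t$ after the start of phase 4,
$$H\ge\theta e^{-2t}\big(\tfrac{19}{18}-\delta\big),\qquad y=\tfrac12\big(1-\theta^2e^{-2t}\big),\qquad z=\big(\tfrac12-\delta\big)\big(1-\theta e^{-t}\big).$$
So in phase 4 the function $g=s-\frac12$ satisfies $g(0)\ge-e^{-40}$ and
$$
\begin{aligned}
\dot g+\tfrac72g&=-\tfrac34+y+\tfrac z2+\tfrac H4\\
&\ge\frac\theta4\,e^{-2t}\Big(\frac{19}{18}-2\theta-e^t\Big)-\delta\\
&=\frac{e^{-2t}}{432}\Big(\frac{28}{27}-e^t\Big)-\delta .
\end{aligned}
$$
Multiply by $e^{7t/2}$ and integrate up to $\tau=\ln\frac{28}{27}$. This gives
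$$g(\tau)\ \ge\ \frac{e^{-7\tau/2}}{432}\int_0^\tau e^{3t/2}\Big(\frac{28}{27}-e^t\Big)\,dt-\delta\tau-e^{-40}.$$
The integral is at least
$$\int_0^\tau e^{t}\Big(\frac{28}{27}-e^t\Big)\,dt=\frac1{2\cdot27^2}=\frac1{1458}.$$
By Bernoulli's inequality, $e^{-7\tau/2}=(1-\frac1{28})^{7/2}\ge\frac78$. Also $\tau\le\frac1{27}$. Therefore
$$g(\tau)\ \ge\ \frac7{5\,038\,848}-\frac\delta{27}-e^{-40}\ >\ 1.38\cdot10^{-6}-0.05\cdot10^{-6}\ >\ \delta.\qquad∎$$

**Proof of Theorem 1.** Suppose that every visited set has value at most $\alpha$. At step $i$ the algorithm picks a move of largest potential, so it does at least as well as the random move of Lemma 6. Since $\gamma_i\ge0$,
$$\gamma_i\cdot x(\sigma_i)\ \ge\ \gamma_i\cdot\Big(K_i\,x(\sigma_{i-1})+\tfrac1Nb_{k(i)}\Big).$$
Subtracting $\gamma_i\cdot\xi_i$ and using (5) gives
$$\gamma_i\cdot\big(x(\sigma_i)-\xi_i\big)\ \ge\ \gamma_{i-1}\cdot\big(x(\sigma_{i-1})-\xi_{i-1}\big).$$
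As $x(\sigma_0)=\xi_0=0$, we conclude that $\gamma_\ell\cdot x(\sigma_\ell)\ge\gamma_\ell\cdot\xi_\ell$. The left side is the value of the final set. The right side exceeds $\alpha$ by Lemma 7. This is a contradiction.

The returned set therefore has value greater than
$$\alpha=\alpha\rho f(O)\ \ge\ \big(\tfrac12+1.2\cdot10^{-6}\big)\big(1-10^{-7}\big)f(O)\ \ge\ \big(\tfrac12+10^{-6}\big)f(O).\qquad∎$$

**Proof of Corollary 2.** Let $\mathcal I_1,\mathcal I_2,\mathcal I_3$ be the three matroids and let $\omega$ be the weight function. After discarding elements of negative weight, assume $\omega\ge0$. Define
$$f(X)=\max\{\omega(J):J\subseteq X,\ J\in\mathcal I_3\}=\int_0^\infty r_3\big(\{e\in X:\omega(e)>t\}\big)\,dt,$$
where $r_3$ is the rank function of the third matroid. The integral shows that $f$ is monotone and submodular. The greedy algorithm evaluates $f(X)$ and finds a maximizing set $J$.

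By down-closedness, the maximum of $f$ over $\mathcal I_1\cap\mathcal I_2$ equals the maximum weight of a set in $\mathcal I_1\cap\mathcal I_2\cap\mathcal I_3$. Apply Theorem 1 to obtain $S\in\mathcal I_1\cap\mathcal I_2$, and return a set $J\subseteq S$ with $J\in\mathcal I_3$ and $\omega(J)=f(S)$. ∎

## References

- **[BF]** N. Buchbinder, M. Feldman. Deterministic algorithm and faster algorithm for submodular maximization subject to a matroid constraint. FOCS 2024.
- **[CCPV]** G. Calinescu, C. Chekuri, M. Pál, J. Vondrák. Maximizing a monotone submodular function subject to a matroid constraint. *SIAM J. Comput.*, 2011.
- **[CRSVZ]** C. Chekuri, L. Rohwedder, N. Singer, J. Vondrák, R. Zenklusen. Submodular maximization over bipartite perfect matchings and matroid intersection bases. arXiv:2609.21696, 2026.
- **[CVZ]** C. Chekuri, J. Vondrák, R. Zenklusen. Multi-budgeted matchings and matroid intersection via dependent rounding. SODA 2011.
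- **[Fei]** U. Feige. A threshold of ln n for approximating set cover. *J. ACM*, 1998.
- **[Fel]** M. Feldman. Guess free maximization of submodular and linear sums. *Algorithmica*, 2021.
- **[FeW]** M. Feldman, J. Ward. Submodular maximization over a matroid k-intersection: multiplicative improvement over greedy. arXiv:2602.08473, 2026.
- **[FNSW]** M. Feldman, J. Naor, R. Schwartz, J. Ward. Improved approximations for k-exchange systems. ESA 2011.
- **[FNW]** M. Fisher, G. Nemhauser, L. Wolsey. An analysis of approximations for maximizing submodular set functions II. *Math. Programming Study*, 1978.
- **[FW]** Y. Filmus, J. Ward. Monotone submodular maximization over a matroid via non-oblivious local search. *SIAM J. Comput.*, 2014. arXiv:1204.4526.
- **[GKSS]** A. Ganz Rozenman, A. Kulik, R. Schwartz, M. Singh. A Poisson process for submodular maximization. arXiv:2605.03071, 2026.
- **[HM]** M. Hajiaghayi, D. Mittal. Settling the approximability of k-set packing, k-dimensional matching, and k-matroid intersection. arXiv:2612.07662, 2026.
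- **[HS]** C.-C. Huang, F. Sellier. Matroid-constrained vertex cover. *Theoret. Comput. Sci.*, 2023.
- **[LMNS]** J. Lee, V. Mirrokni, V. Nagarajan, M. Sviridenko. Non-monotone submodular maximization under matroid and knapsack constraints. STOC 2009.
- **[LOSZ]** A. Linhares, N. Olver, C. Swamy, R. Zenklusen. Approximate multi-matroid intersection via iterative refinement. *Math. Programming*, 2020.
- **[LSV]** J. Lee, M. Sviridenko, J. Vondrák. Submodular maximization over multiple matroids via generalized exchange properties. APPROX 2009; *Math. Oper. Res.*, 2010.
- **[NW]** G. Nemhauser, L. Wolsey. Best algorithms for approximating the maximum of a submodular set function. *Math. Oper. Res.*, 1978.
- **[Sch]** A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency*. Springer, 2003.
- **[ST]** N. Singer, T. Thiery. Submodular maximization over many matroids via ordered local search. arXiv:2607.00843, 2026.
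- **[TW]** T. Thiery, J. Ward. An improved approximation for maximum weighted k-set packing. SODA 2023.
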